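\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Rm}{\mathbb R}
\newcommand{\Zm}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Steady Convection Rolls and the One-Third Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Rayleigh--B\'enard convection between stress-free plates has steady solutions whose Nusselt number is asymptotic to a positive multiple of $\Ra^{1/3}$, for every finite Prandtl number and every horizontal period. The constant is the one predicted by Chini and Cox. The proof treats the Nusselt number as the effective diffusivity of an unknown cellular flow, and rests on estimates that are uniform in this flow. We also extend the result to plates with an arbitrary positive slip length.
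\end{abstract}

\section{Introduction}

We consider Rayleigh's model \cite{Ray} of a fluid layer $\Rm\times(0,1)$ heated from below:
\begin{equation}\label{RB}
\begin{aligned}
&\sigma^{-1}(u_t+u\cdot\nabla u)+\nabla p=\Delta u+\Ra\,Te_z,\qquad \nabla\cdot u=0,\\
&T_t+u\cdot\nabla T=\Delta T.
\end{aligned}
\end{equation}
Here $\sigma\in(0,\infty)$ is the Prandtl number and $\Ra$ is the Rayleigh number, which will be large. Points are denoted by $y=(x,z)$, and all fields are $2a$-periodic in $x$. The plates are isothermal and stress-free:
\begin{equation}\label{BC}
T|_{z=0}=1,\qquad T|_{z=1}=0,\qquad u_2=\partial_zu_1=0\quad\text{at }z=0,1.
\end{equation}
The heat flux through the layer is measured by the Nusselt number $\Nus$, the average of $|\nabla T|^2$ over space and long times. The motionless state $u=0$, $T=1-z$ is always a solution, and it has $\Nus=1$.

The classical law $\Nus\sim\Ra^{1/3}$ was proposed by Priestley \cite{Pri} and Malkus \cite{Mal} in 1954. Rigorous work has dealt almost exclusively with upper bounds. One has $\Nus\le C\,\Ra^{1/2}$ for large $\Ra$ in great generality \cite{How,DC}, and $\Nus\le C\,\Ra^{5/12}$ for \eqref{RB}--\eqref{BC} \cite{WD}. The recent preprint \cite{DJLW} obtains the exponent $2/5$ for stress-free plates. In the other direction, steady convecting solutions are known to bifurcate from the motionless state \cite{Rab}, but this gives no growth of $\Nus$. A lower bound for stochastically forced convection was recently proved in \cite{FPa}. Its authors note that they know of no unconditional lower bound growing with $\Ra$ for the standard equations. In this paper we show that the one-third law is attained by exact solutions of \eqref{RB}--\eqref{BC}.

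The candidates for such solutions have long been known. They are steady rolls with thin boundary layers. These were studied by formal asymptotics in \cite{TO} for $\sigma=\infty$ and by Chini and Cox \cite{CC} for finite $\sigma$, and they were computed in \cite{WGLCD}. Let us describe the prediction of \cite{CC}. A roll fills the rectangle $\Omega=(0,a)\times(0,1)$. By the Prandtl--Batchelor principle \cite{Bat}, its vorticity should be constant away from $\partial\Omega$. Thus $u\approx\lambda\Ra^{2/3}\nabla^\perp\phi_0$ for some $\lambda>0$, where $\nabla^\perp=(-\partial_z,\partial_x)$ and
\[
-\Delta\phi_0=1\ \text{ in }\Omega,\qquad \phi_0=0\ \text{ on }\partial\Omega.
\]
The circulation of $\nabla^\perp\phi_0$ along $\partial\Omega$ equals $a$, and each horizontal side contributes $\xi_0=\int_0^a\partial_z\phi_0(x,0)dx$ to it. The temperature in the boundary layer should then be given by a solution $F(\xi,h)$, $a$-periodic in $\xi$, of the Childress problem \cite{Chi}
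\begin{equation}\label{child}
\begin{aligned}
&F_\xi=F_{hh}\quad\text{for }h>0,\\
&F(\xi,0)=\tfrac12\ \text{ on }(0,\xi_0),\qquad F(\xi,0)=-\tfrac12\ \text{ on }(\tfrac a2,\tfrac a2+\xi_0),\\
&F_h(\xi,0)=0\ \text{ on }(\xi_0,\tfrac a2)\cup(\tfrac a2+\xi_0,a).
\end{aligned}
\end{equation}
We require $F$ to be smooth away from the four points where the boundary condition changes, and to satisfy $|F|\le Ce^{-ch}$ for some $c,C>0$. There is exactly one such solution (see Lemma \ref{lem-T}), and we let
\[
E_a=\int_0^a\!\!\int_0^\infty F_h^2\,dh\,d\xi,\qquad \lambda_*=(E_a/a)^{2/3}.
\]
The boundary layer gives $\Nus\approx\sqrt\lambda\,(E_a/a)\Ra^{1/3}$, while the balance of viscous dissipation and the work of buoyancy gives $\Nus\approx\lambda^2\Ra^{1/3}$. This selects $\lambda=\lambda_*$. Our main result is that these rolls exist.

\begin{thm}\label{thm-main}
For any $a>0$ and $\sigma\in(0,\infty)$ there is $\Ra_0$ such that \eqref{RB}--\eqref{BC} has a family of smooth steady $2a$-periodic solutions, one for each $\Ra\ge\Ra_0$, with
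\begin{equation}\label{main}
\lim_{\Ra\to\infty}\frac{\Nus}{\Ra^{1/3}}=\Big(\frac{E_a}{a}\Big)^{4/3}>0.
\end{equation}
Moreover, $\Ra^{-2/3}u\to\lambda_*\nabla^\perp\phi_0$ uniformly on $\bar\Omega$, while $T\to\frac12$ and $\Ra^{-2/3}(\partial_zu_1-\partial_xu_2)\to\lambda_*$ locally uniformly in $\Omega$.
\end{thm}

The limit in \eqref{main} does not depend on $\sigma$. Planar solutions also solve the three-dimensional equations, so we obtain the following restriction on a priori estimates.

\begin{corollary}
In two or three dimensions, and for any fixed finite Prandtl number and horizontal periods, no bound $\Nus=o(\Ra^{1/3})$ holds for all solutions between stress-free plates.
\end{corollary}

{\it Remark.} We make no claim about the stability of the rolls, and the proof gives no useful value of $\Ra_0$. It does not cover $\sigma=\infty$ or no-slip plates.
\medskip

After reflection across the sides of $\Omega$, a roll becomes a periodic cellular flow, and $\Nus$ becomes its effective diffusivity in the vertical direction. For a large multiple of a \emph{given} smooth cellular flow this quantity is well understood \cite{Chi,Sow,FP,Kor,NPR}. In particular, convergence to the Childress problem is proved in \cite{NPR}. Here the flow is unknown, it has a boundary layer of its own, and its limit $\nabla^\perp\phi_0$ is not Lipschitz at the corners. Prandtl--Batchelor flows have been constructed by matched expansions in a disc \cite{FGLT}, where the boundary carries no stagnation points.

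We use no expansion. Instead we follow the idea of Ryzhik and Zlato\v s \cite{RZ}, which builds on \cite{NR}: in the plane, the maximum principle converts energy estimates into pointwise ones, with constants independent of the flow. They used it to compare KPP front speeds with the effective diffusivity. In our setting it takes the following form.

\begin{prop}\label{prop-osc}
There is a universal constant $C$ with the following property. Let $l,H,\nu,\gamma>0$, and let $\phi\in C^1(\bar\Omega)$ vanish on $\partial\Omega$. Assume that for each $l'\in[l,l+2H]$ the set $\{\phi=l'\}$ is a single closed curve on which $\nabla\phi\ne0$, and that $\int_{\{\phi=l'\}}|\nabla\phi|\le\gamma$. If $f$ is continuous on $\{\phi\ge l\}$ and is a weak solution of $\nabla^\perp\phi\cdot\nabla f=\nu\Delta f$ in $\{\phi>l\}$, then
\[
\osc_{\{\phi\ge l+2H\}}f\le C\,\frac{\sqrt{\gamma\nu}}{H}\osc_{\{\phi\ge l\}}f.
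\]
\end{prop}

{\it Remark.} Oscillation estimates along streamlines of a fixed smooth flow appear in \cite{NPR}. What matters for us is that the flow enters only through its circulation.
\medskip

Estimates of this kind let us use the Schauder theorem. We freeze the flow, solve for the temperature and the vorticity, and show that the new vorticity is again nearly constant. The main difficulty is to exclude small eddies in the corners. The constant vorticity induces a strain of order $\ln\Ra$ there, and we show that the boundary layer induces only $o(\ln\Ra)$.

Section \ref{sec-proof} is devoted to Proposition \ref{prop-osc} and Theorem \ref{thm-main}. In Section \ref{sec-ext} we treat plates with friction and give two examples.

\section{Construction of the rolls}\label{sec-proof}

\subsection{The proof of Proposition \ref{prop-osc}}

Let $v=\nabla^\perp\phi$. As $v$ is bounded, $f\in W^{2,q}_{\rm loc}(\{\phi>l\})$ for all $q<\infty$. Denote by $O_0$ and $O$ the oscillations of $f$ on $\{\phi\ge l\}$ and $\{\phi\ge l+2H\}$. We may assume that $O>0$ and that the minimum of $f$ on the second set is $0$.

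Let $\eta_0$ vanish near $l$, equal $1$ on $[l+H,\infty)$, and satisfy $|\eta_0'|\le 2/H$. When the equation is tested with $\eta_0(\phi)^2f$, the advection term drops out. The coarea formula then gives
\begin{equation}\label{cacc}
\int_{\{\phi>l+H\}}|\nabla f|^2dy\le 4\int f^2\eta_0'(\phi)^2|\nabla\phi|^2dy\le \frac{C\gamma}{H}O_0^2.
\end{equation}

By the maximum principle, no component of $\{f>2O/3\}$ or $\{f<O/3\}$ is compactly contained in $\{\phi>l\}$. Hence each of these open sets contains a simple polygonal arc crossing the annulus $\{l+H<\phi<l+2H\}$. This is the step taken from \cite[Proposition 2.5]{RZ}. The two arcs cut the annulus into two parts. Let $U$ be one of them.

Take a smooth $G$ with $G=0$ on $(-\infty,O/3]$, $G=1$ on $[2O/3,\infty)$, $|G'|\le C/O$ and $|G''|\le C/O^2$. Take also $\eta\in C_c^\infty(l+H,l+2H)$ with $0\le\eta\le1$, $|\eta'|\le C/H$ and $\int\eta=H/2$. The field $\eta(\phi)v$ is divergence free, and its flux through either arc is $\pm H/2$. Since $G(f)$ equals $1$ on one arc and $0$ on the other,
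\[
\frac H2=\Big|\int_U\eta(\phi)v\cdot\nabla G(f)\,dy\Big|=\nu\Big|\int_U\eta(\phi)G'(f)\Delta f\,dy\Big|.
\]
The function $\eta(\phi)G'(f)$ vanishes near $\partial U$. Integrating by parts, and using \eqref{cacc} and $O\le O_0$, we find
\[
\frac H2\le\nu\int_U\Big(|G''(f)||\nabla f|^2+|G'(f)||\eta'(\phi)||\nabla\phi||\nabla f|\Big)dy\le\frac{C\gamma\nu}{H}\,\frac{O_0^2}{O^2}.
\]
This is the claimed bound. $\Box$

\subsection{A fixed point formulation}

Let $\eps=\Ra^{-1/3}$, $T=\frac12+\theta$ and $u=\eps^{-2}v$. Given a bounded function $\omega$ on $\Omega$, we define successively $\phi$, $\theta$ and $\zeta$ by
\begin{align}
&-\Delta\phi=\omega,\quad v=\nabla^\perp\phi, &&\phi|_{\partial\Omega}=0,\label{eq-phi}\\
&v\cdot\nabla\theta=\eps^2\Delta\theta, &&\theta|_{z=0}=\tfrac12,\quad\theta|_{z=1}=-\tfrac12,\quad\theta_x|_{x=0,a}=0,\label{eq-theta}\\
&v\cdot\nabla\zeta=\sigma\eps^2\Delta\zeta-\sigma\eps\theta_x, &&\zeta|_{\partial\Omega}=0.\label{eq-zeta}
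\end{align}
To solve these problems, extend $\omega$ to the torus $\Rm^2/(2a\Zm\times2\Zm)$ as an odd function of $x$ and of $z$. Write $\theta=\frac12-z+\chi$, so that \eqref{eq-theta} becomes the cell problem
\[
v\cdot\nabla\chi-\eps^2\Delta\chi=v_2.
\]
The equations for $\phi$, $\chi$ and $\zeta$ have unique mean-zero solutions on the torus, and the boundary conditions follow by symmetry. For fixed $\eps$, the map $\omega\mapsto\zeta$ is continuous from $L^4$ to $W^{2,4}$, and it is compact because $\omega\mapsto v\in C^0$ is compact.

If $\zeta=\omega$, then all three functions are smooth by elliptic regularity, and \eqref{eq-zeta} is the curl of the steady momentum equation. The pressure is even about $x=0$ and $x=a$, hence periodic. So a fixed point gives a steady solution of \eqref{RB}--\eqref{BC}.

The maximum principle yields $|\theta|\le\frac12$ on $\Omega$. Testing the cell problem with $\chi$, and \eqref{eq-zeta} with the first integral $\phi$, we obtain
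\begin{equation}\label{balance}
\int_\Omega\nabla\zeta\cdot\nabla\phi\,dy=\frac1\eps\int_\Omega\theta\phi_x\,dy=\eps\int_\Omega|\nabla\theta|^2dy-\eps a.
\end{equation}
If $\omega$ is even about the center $y_c$ of $\Omega$, then so are $\phi$ and $\zeta$, while $\theta$ is odd. In that case $\theta(y_c)=0$.

We now introduce coordinates near $\partial\Omega$. Let $\Phi$ map $\Omega$ conformally onto the unit disc, with $\Phi(y_c)=0$. Put $n=-\ln|\Phi|$, and let $s\in\Rm/2\pi\Zm$ be the conjugate function with $\nabla s=\nabla^\perp n$. Let $r=r(y)$ be the distance from $y$ to the nearest corner, and $d(s)$ the distance from $s$ to the set of its four values at the corners. The function $n$ extends harmonically across $\partial\Omega$ by odd reflection. Since it is positive in $\Omega$, near the origin it has the form $n=xz(c_0+O(r^2))$ with $c_0>0$, and the other corners are alike. Therefore, on $\{n\le1\}$,
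\begin{equation}\label{conf}
|\nabla n|\asymp r,\qquad n\asymp r\dist(y,\partial\Omega),\qquad r^2\asymp d(s)+n.
\end{equation}

Fix a compact interval $J\subset(0,\infty)$, and set
\[
\Lambda=\ln(1/\eps),\qquad\delta=(\ln\Lambda)^{-1/3}.
\]
Let $\cK$ be the set of pairs $(\lambda,\omega)\in J\times L^4(\Omega)$ such that $\omega$ is even about $y_c$ and
\begin{equation}\label{class}
\begin{aligned}
&|\omega-\lambda|\le\delta &&\text{on }\{n\ge\eps\Lambda^2\},\\
&|\omega|\le\delta &&\text{on }\{r\le\sqrt\eps\,\Lambda^{-2}\},\\
&|\omega|\le\min\{\Lambda^{2/3},\eps^{-3}r^{1/2}\} &&\text{on }\Omega.
\end{aligned}
\end{equation}
This set is closed, bounded and convex. For small $\eps$ it contains $(\lambda,\lambda1_{\{n\ge\eps\}})$ for each $\lambda\in J$.

From now on $\eps$ is small and $(\lambda,\omega)\in\cK$. The constants $c,C>0$ and those implied by $\asymp$ depend only on $a$, $\sigma$ and $J$. The symbols $o(\cdot)$ refer to $\eps\to0$ and are uniform over $\cK$.

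\subsection{The proof of Theorem \ref{thm-main}}

The theorem follows from two lemmas, one for the temperature and one for the vorticity.

\begin{lemma}\label{lem-T}
Problem \eqref{child} has a unique solution, $0<E_a<\infty$, and
\[
\eps\int_\Omega|\nabla\theta|^2dy=\sqrt\lambda\,E_a+o(1).
\]
Moreover, $\theta=o(1)$ on compact subsets of $\Omega$.
\end{lemma}

\begin{lemma}\label{lem-Z}
We have $\|\zeta\|_\infty=o(\Lambda^{2/3})$ and $\|\nabla\zeta\|_4=o(\eps^{-3})$. In addition,
\[
|\zeta-\zeta(y_c)|\le C\eps\ \text{ on }\{n\ge\eps\Lambda^2\},\qquad |\zeta|=o(\delta)\ \text{ on }\{r\le\sqrt\eps\,\Lambda^{-2}\}.
\]
\end{lemma}

Let us assume both for the moment. Take $J=[\lambda_*/2,2\lambda_*]$ and consider the continuous compact map
\[
(\lambda,\omega)\mapsto(\lambda',\zeta),\qquad\lambda'=\zeta(y_c).
\]
By Lemma \ref{lem-Z} and Morrey's inequality, the pair $(\lambda',\zeta)$ satisfies \eqref{class}. We need to check that $\lambda'\in J$.

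By \eqref{conf}, the set $\{n<\eps\Lambda^2\}$ has area at most $C\eps\Lambda^3$. Thus \eqref{class} gives
\begin{equation}\label{close}
\|\omega-\lambda\|_4=o(1),\qquad\text{and hence}\qquad\|\phi-\lambda\phi_0\|_{C^1(\bar\Omega)}=o(1).
\end{equation}
In the same way $\|\zeta-\lambda'\|_4=o(1)$. The left side of \eqref{balance} equals $\int_\Omega\zeta\omega\,dy$, so Lemma \ref{lem-T} shows that $\lambda'(a\lambda+o(1))=\sqrt\lambda\,E_a+o(1)$. That is,
\begin{equation}\label{amp}
\lambda'=\lambda_*\sqrt{\lambda_*/\lambda}+o(1).
\end{equation}
The main term lies in $[\lambda_*/\sqrt2,\sqrt2\lambda_*]$. Therefore $\cK$ is mapped into itself when $\eps$ is small, and the Schauder theorem provides a fixed point.

At a fixed point, \eqref{amp} forces $\lambda=\lambda_*+o(1)$. Consequently
\[
\eps\,\Nus=\frac\eps a\int_\Omega|\nabla\theta|^2dy\to\frac{\sqrt{\lambda_*}\,E_a}{a}=\Big(\frac{E_a}a\Big)^{4/3}.
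\]
The other claims follow from \eqref{class}, \eqref{close} and Lemma \ref{lem-T}. $\Box$

\subsection{The streamlines near the boundary}

Both lemmas use the fact that flows from $\cK$ have no eddies near $\partial\Omega$. Let
\[
S(\rho)=\min\{\ln(e+1/\rho),\Lambda\},\qquad S(0)=\Lambda.
\]
This function is non-increasing, $S\ge1$, and $|S(\rho)-S(\rho')|\le|\ln(\rho/\rho')|$.

\begin{lemma}\label{lem-geom}
There is $n_0\in(0,1)$, depending only on $a$ and $J$, such that on $\{n\le n_0\}$,
\begin{equation}\label{geom}
|\nabla\phi|\le CrS(r),\qquad\nabla\phi\cdot\nabla n\ge cr^2S(r).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Consider the corner at the origin and fix a small $r_0>0$. For any bounded $\omega$ and $r\le r_0/4$, the solution of \eqref{eq-phi} satisfies
\begin{equation}\label{BS}
\nabla\phi=I(r)\,(z,x)+O(r\|\omega\|_\infty),\qquad I(r)=\frac4\pi\int_{\Omega\cap\{2r<|y'|<r_0\}}\frac{x'z'}{|y'|^4}\,\omega(y')\,dy'.
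\end{equation}
This is a simple version of the expansion used for the Euler equation in \cite{KS,Zla}. To verify it, write $Z=x+iz$. Up to a bounded even harmonic function, whose gradient is $O(r\|\omega\|_\infty)$, $\phi$ is the Newtonian potential of the extended $\omega$ restricted to $\{|Z'|<r_0\}$. So
\[
\phi_x-i\phi_z=\frac1{2\pi}\int_{|Z'|<r_0}\frac{\omega(y')}{Z'-Z}\,dy'+O(r\|\omega\|_\infty).
\]
The disc $|Z'|\le2r$ contributes $O(r\|\omega\|_\infty)$. Outside it, the kernel equals $1/Z'+Z/Z'^2+O(r^2/|Z'|^3)$. Since $\omega$ is odd in each variable, $1/Z'$ and the real part of $1/Z'^2$ integrate to zero, and \eqref{BS} follows.

Suppose first that $r\le\eps^{1/20}$, so that $S(r)\asymp\Lambda$. We split $I(r)$ according to \eqref{class}.

The set $\{n\ge\eps\Lambda^2\}$ contributes an amount $\asymp\Lambda$. Indeed, $\omega\asymp1$ and $|y'|\ge\sqrt\eps$ there, and the set contains all points with $\eps^{1/30}<|y'|<r_0$ and polar angle $\vartheta\in(\pi/6,\pi/3)$.

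The set $\{|y'|\le\sqrt\eps\Lambda^{-2}\}$ contributes $O(\delta\Lambda+1)$. Here we use $|\omega|\le\eps^{-3}|y'|^{1/2}$ when $|y'|\le\eps^6$, and $|\omega|\le\delta$ otherwise.

On the remaining set, $\ln|y'|$ ranges for each $\vartheta$ over an interval of length at most $C\ln\Lambda+|\ln\sin2\vartheta|$. This set therefore contributes $O(\Lambda^{2/3}\ln\Lambda)$.

Hence $I(r)\asymp\Lambda$, while the error in \eqref{BS} is $o(r\Lambda)$. Since $\nabla n=c_0(z,x)+O(r^3)$, we obtain \eqref{geom}.

Next let $\eps^{1/20}\le r\le r_1$, with $r_1$ a small constant. Replace $\omega$ by $\lambda$ on $\{n<\eps\Lambda^2\}$. This changes $\omega$ in $L^4$, and thus $\nabla\phi$ in $L^\infty$, by $O(\eps^{1/5})=o(r)$. The modified vorticity lies in $[\lambda-\delta,\lambda+\delta]$, so \eqref{BS} gives $\nabla\phi=I\,(z,x)+O(r)$ with $I\asymp\ln(1/r)$. This proves \eqref{geom} if $r_1$ is small enough.

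Finally, on $\partial\Omega\cap\{r\ge r_1\}$ we have $\nabla\phi_0\cdot\nabla n>0$ by the Hopf lemma. Continuity and \eqref{close} give \eqref{geom} for $r\ge r_1$ and $n\le n_0$. $\Box$
\medskip

Let us draw some consequences. In the coordinates $(s,n)$, the lemma says that
\begin{equation}\label{phin}
\phi_n\asymp S(r),\qquad|\phi_s|\le CS(r)\qquad\text{for }n\le n_0.
\end{equation}
Integrating in $n$ and using \eqref{conf}, we get
\begin{equation}\label{phisize}
cnS(r)\le\phi\le C\Lambda n\qquad\text{for }n\le n_0,
\end{equation}
while $\phi\ge c$ on $\{n\ge n_0\}$ by \eqref{close}. On the collar $\mathcal N=\{\phi\le\sqrt\eps\}$ we thus have $n\le C\sqrt\eps$. It follows that
\begin{equation}\label{SS}
S(r)\asymp S(d(s))\qquad\text{on }\mathcal N,
\end{equation}
because either $r^2\asymp d(s)$, or both sides are comparable to $\Lambda$.

For $0<l\le\sqrt\eps$, the level set $\{\phi=l\}$ is a graph over $s$. Its circulation equals $\int_{\{\phi>l\}}\omega\,dy\le C$. We may therefore iterate Proposition \ref{prop-osc}, with $H$ a large multiple of $\eps$. If $v\cdot\nabla f=\nu\Delta f$ in $\{\phi>l\}$, with $\nu=\eps^2$ or $\nu=\sigma\eps^2$, this gives
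\begin{equation}\label{decay}
\osc_{\{\phi\ge l'\}}f\le Ce^{-c(l'-l)/\eps}\osc_{\{\phi\ge l\}}f,\qquad 0<l\le l'\le\sqrt\eps.
\end{equation}
Since $|\theta|\le\frac12$ and $\theta(y_c)=0$, we conclude that
\begin{equation}\label{thetadecay}
|\theta|\le C\exp\big(-c\min\{\phi,\sqrt\eps\}/\eps\big).
\end{equation}

\subsection{The proof of Lemma \ref{lem-T}}

The last claim of the lemma follows from \eqref{thetadecay}.

Let $F$ be any solution of \eqref{child} and put $Q(\xi)=\int_0^\infty F\,dh$. Both $Q$ and $\int_0^\infty F^2dh$ are continuous in $\xi$ by dominated convergence. On each of the four open intervals,
\[
Q'(\xi)=-F_h(\xi,0),\qquad\frac12\frac d{d\xi}\int_0^\infty F^2dh=-\int_0^\infty F_h^2dh+F(\xi,0)Q'(\xi).
\]
So $Q$ takes constant values $Q_+$ on $(\xi_0,\frac a2)$ and $Q_-$ on $(\frac a2+\xi_0,a)$. Integration over a period gives
\begin{equation}\label{EQ}
E_a=Q_+-Q_-.
\end{equation}
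This number is finite, and it is positive since $F\not\equiv0$. The same computation for the difference of two solutions has no boundary term, which proves uniqueness. Existence will come out of the following argument.

It suffices to consider a sequence $\eps\to0$ and elements of $\cK$ whose first components converge. We call their limit $\lambda$ as well, and we pass to subsequences freely. On $\mathcal N$ write $\theta=f(s,h)$ with $h=\phi/\eps$. Then $|f|\le Ce^{-ch}$ and $\eps\,ds\,dh=(v\cdot\nabla s)\,dy$. By \eqref{balance} and \eqref{thetadecay},
\begin{equation}\label{flux}
\eps\int_\Omega|\nabla\theta|^2dy=\iint f\,\frac{v\cdot\nabla z}{v\cdot\nabla s}\,ds\,dh+o(1).
\end{equation}
Since $v\cdot\nabla s=\nabla\phi\cdot\nabla n$, Lemma \ref{lem-geom} bounds the fraction by $C/r\le Cd(s)^{-1/2}$. This is integrable in $s$, and so
\begin{equation}\label{energy}
\iint\phi_nf_h^2\,ds\,dh=\eps\iint_{\mathcal N}\theta_n^2\,ds\,dn\le\eps\int_\Omega|\nabla\theta|^2dy\le C.
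\end{equation}
Thus, on bounded ranges of $h\ge0$, we have $f\to\bar f$ weakly-$*$ in $L^\infty$ and $f_h\to\bar f_h$ weakly in $L^2$. The limit satisfies $|\bar f|\le Ce^{-ch}$. It also keeps the boundary values $\pm\frac12$ on the two intervals that correspond to the plates.

Let $\varphi(s,h)$ be $C^1$ with bounded support, and let it vanish at $h=0$ on these two intervals. Test \eqref{eq-theta} with $\varphi(s,\phi/\eps)$. By the conformal invariance of the Dirichlet form,
\begin{equation}\label{weak}
\iint f\varphi_s\,ds\,dh=\iint\phi_nf_h\varphi_h\,ds\,dh+\iint\theta_s(\phi_s\varphi_h+\eps\varphi_s)\,ds\,dn,
\end{equation}
where $\theta_s$ and $\phi_s$ are taken at fixed $n$. Put $k(s)=\partial_n\phi_0(s,0)$. For fixed $(s,h)$ with $d(s)>0$, \eqref{close} gives $\phi_n\to\lambda k(s)$ and $\phi_s\to0$. By \eqref{phin} and \eqref{SS}, both functions are bounded by $C\ln(e+1/d(s))$, so they also converge in $L^2$ on the support of $\varphi$. By \eqref{energy}, the square of the last term in \eqref{weak} is at most
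\[
C\iint_{\operatorname{supp}\varphi}\frac{\phi_s^2+\eps^2}{\phi_n}\,ds\,dh\to0.
\]
Hence $\iint\bar f\varphi_s=\lambda\iint k\bar f_h\varphi_h$.

Let $\xi(s)=\int k\,ds$, measured from the corner $(a,0)$. This is the circulation of $\nabla^\perp\phi_0$ along $\partial\Omega$. Write $\bar f(s,h)=F(\xi(s),h/\sqrt\lambda)$. By density, the last identity extends to test functions that are $C^1$ in $(\xi,h)$, so $F$ is a weak solution of \eqref{child}. It is smooth for $h>0$. Odd and even reflections show that it is smooth up to the four open boundary intervals. Thus $F$ is the solution of \eqref{child}.

Finally, the fraction in \eqref{flux} converges almost everywhere to $dz/ds$, computed along $\partial\Omega$. It has an integrable majorant, so the right side of \eqref{flux} tends to
\[
\sqrt\lambda\oint_{\partial\Omega}Q\,dz=\sqrt\lambda\,(Q_+-Q_-).
\]
In view of \eqref{EQ}, the lemma is proved. $\Box$

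\subsection{The proof of Lemma \ref{lem-Z}}

The main step is a pointwise bound in the boundary layer.

\begin{lemma}\label{lem-layer}
There is $\alpha\in(0,1)$, depending only on $a$, $\sigma$ and $J$, such that if $y_0\in\Omega$ and $h=\phi(y_0)/\eps\le\Lambda^{6/5}$, then
\begin{equation}\label{layer}
|\zeta(y_0)|\le\frac C{\sqrt{S(h)}}+C\min\{1,h\}^\alpha\sqrt{(1+h)\ln\Lambda}.
\end{equation}
\end{lemma}

We first deduce Lemma \ref{lem-Z} from it. If $r\le\sqrt\eps\Lambda^{-2}$, then $h\le C\Lambda^{-3}$ by \eqref{conf} and \eqref{phisize}. Hence $|\zeta|\le C(\ln\Lambda)^{-1/2}=o(\delta)$ there. Also, \eqref{layer} gives $|\zeta|=o(\Lambda^{2/3})$ outside $U=\{\phi>\eps\Lambda^{6/5}\}$.

On $U$ we have $|\theta|\le\eps^2$ by \eqref{thetadecay}. Let $w\in H^1_0(\Omega)$ solve \eqref{eq-zeta} with $\theta1_U$ in place of $\theta$. Testing with $(\pm w-m)_+$ for $m\ge0$ removes the advection term and gives
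\[
\|\nabla(\pm w-m)_+\|_2\le\eps\,|\{\pm w>m\}|^{1/2}.
\]
By Stampacchia's iteration \cite{Sta}, this implies $\|w\|_\infty\le C\eps$. The function $\zeta-w$ is continuous on $\bar U$ and solves the homogeneous equation in $U$. The maximum principle now yields $\|\zeta\|_\infty=o(\Lambda^{2/3})$.

By \eqref{decay}, the oscillation of $\zeta-w$ on $\{\phi\ge2\eps\Lambda^{6/5}\}$ is at most $\eps$. This set contains $\{n\ge\eps\Lambda^2\}$ by \eqref{phisize}, so $|\zeta-\zeta(y_c)|\le C\eps$ there. Lastly, on the torus
\[
\Delta\zeta=\nabla\cdot(\sigma^{-1}\eps^{-2}\zeta v+\eps^{-1}\chi e_x),
\]
and therefore $\|\nabla\zeta\|_4\le C\eps^{-2}\Lambda^{2/3}$. $\Box$

\subsection{The proof of Lemma \ref{lem-layer}}

We will straighten the streamlines by a change of variables of von Mises type, chosen to have bounded distortion up to the corners. In a frame moving with the flow, our equations then become uniformly parabolic, and the following classical estimates apply. Part (i) is from \cite{Nash,Mos} and, for the gradient bound, \cite{GS}. Part (ii) is from \cite{Aro}. We write $\mathcal Q_R$ for a cylinder $\{|\tau-\bar\tau|<R^2,\ |Y-\bar Y|<R\}$ with a given center.

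\begin{prop}\label{prop-par}
Let $\cA(\tau,Y)$ be a measurable symmetric matrix on $\Rm\times\Rm^2$ with eigenvalues in $[1/C_0,C_0]$. There are $\alpha\in(0,1)$, $q>2$ and $c,C>0$, depending only on $C_0$, such that the following hold for the equation $w_\tau=\nabla\cdot(\cA\nabla w)$.

(i) A weak solution with $|w|\le1$ on $\mathcal Q_{2R}$ satisfies on $\mathcal Q_R$
\[
|w(\tau,Y)-w(\tau',Y')|\le C\Big(\frac{|\tau-\tau'|^{1/2}+|Y-Y'|}R\Big)^\alpha,\qquad
\Big(\frac1{|\mathcal Q_R|}\int_{\mathcal Q_R}|\nabla w|^q\Big)^{1/q}\le\frac CR.
\]

(ii) The fundamental solution with pole at $(0,Y')$ satisfies
\[
0\le P(\tau,Y;Y')\le C\tau^{-1}e^{-c|Y-Y'|^2/\tau}.
\]
\end{prop}

We begin with an energy bound. By \eqref{conf} and \eqref{phisize}, we have $\phi\ge crS(r)\dist(y,\partial\Omega)$ on $\mathcal N$. So by \eqref{thetadecay}, the integral of $\theta^2$ over $\mathcal N\cap\{\rho\le r\le2\rho\}$ is at most $C\eps/S(\rho)$. We sum this over dyadic $\rho\ge\eps$. The rest of $\Omega$ contributes $O(\eps^2)$, and thus $\|\theta\|_2^2\le C\eps\ln\Lambda$. Testing \eqref{eq-zeta} with $\zeta$ gives
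\begin{equation}\label{Zenergy}
\|\nabla\zeta\|_2^2\le\eps^{-2}\|\theta\|_2^2\le C\eps^{-1}\ln\Lambda.
\end{equation}

Next, define on $\mathcal N$ the coordinates
\[
X_1=\int_0^sS(d(s'))\,ds',\qquad X_2=\phi.
\]
They identify $\mathcal N$ with the strip $\{0\le X_2\le\sqrt\eps\}$, taken modulo a period $\asymp1$ in $X_1$. By \eqref{conf}, \eqref{geom} and \eqref{SS},
\[
j:=|\det\nabla X|=v\cdot\nabla X_1\asymp r^2S(r)^2,\qquad|\nabla X|\le CrS(r).
\]
Hence the matrix $\cA=j^{-1}\nabla X\,\nabla X^T$ has eigenvalues $\asymp1$, and the vector $b=j^{-1}\partial_xX$ satisfies $|b|\le Cj^{-1/2}$. Let $\theta_0=\theta(y_0)$. Changing variables in the weak forms of \eqref{eq-theta} and \eqref{eq-zeta}, we obtain
\begin{equation}\label{mises}
\theta_{X_1}=\eps^2\nabla_X\cdot(\cA\nabla_X\theta),\qquad
\zeta_{X_1}=\sigma\eps^2\nabla_X\cdot(\cA\nabla_X\zeta)-\sigma\eps\nabla_X\cdot\big((\theta-\theta_0)b\big).
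\end{equation}
The constant $\theta_0$ could be inserted because $\theta_x=(\theta-\theta_0)_x$.

The stagnation points now appear only through the singularities of $b$. Over one period, $\int|b|^2dX\le C|\mathcal N|$. Let $D(X_1)$ be the distance from $X_1$ to the set of its values at the corners. Then $d(s)\le D\le Cd(s)S(d(s))$, so $DS(D)\le Cj$ and
\[
|b|\le C\,(DS(D))^{-1/2}.
\]
Let $q'<2$ be the exponent conjugate to $q$. For any interval $I$ of length $\ell\le1$ and any $X_2$, it follows that
\begin{equation}\label{bbound}
\Big(\frac1\ell\int_I|b|^{q'}dX_1\Big)^{1/q'}\le\frac C{\sqrt{\ell S(\ell)}}.
\end{equation}

We now pass to the moving frame, by evaluating all functions at
\[
X=(X_1(y_0)-\tau+\eps Y_1,\ \eps Y_2).
\]
The point $y_0$ corresponds to $\tau=0$ and $Y=Y_0:=(0,h)$. For $\tau\in\Rm$ and $0<Y_2<\eps^{-1/2}$, equations \eqref{mises} become
\begin{equation}\label{moving}
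-\theta_\tau=\nabla\cdot(\cA\nabla\theta),\qquad-\zeta_\tau=\sigma\nabla\cdot(\cA\nabla\zeta)-\sigma\nabla\cdot\big((\theta-\theta_0)b\big),
\end{equation}
where $\nabla=\nabla_Y$. Apply Proposition \ref{prop-par}(i), with time reversed and $R=h/4$, around $(0,Y_0)$. Together with $|\theta|\le\frac12$, it shows that throughout this region
\begin{equation}\label{holder}
|\theta-\theta_0|\le C\min\Big\{1,\frac{|\tau|^{1/2}+|Y-Y_0|}h\Big\}^\alpha.
\end{equation}

Extend $\cA$ by the identity for $Y_2>\eps^{-1/2}$. Then extend it to $Y_2<0$ so that the operator commutes with the reflection $Y_2\to-Y_2$. Let $P$ be the fundamental solution for the matrix $\sigma\cA$, and put
\[
\Gamma(\tau,Y)=P(\tau,Y;Y_0)-P(\tau,Y;-Y_0).
\]
This solution is odd in $Y_2$. As a function of its pole, $P$ solves the adjoint equation. So the two parts of Proposition \ref{prop-par} give
\begin{equation}\label{gamma}
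|\Gamma(\tau,Y)|\le\frac C\tau\min\Big\{1,\frac h{\sqrt\tau}\Big\}^\alpha e^{-c|Y-Y_0|^2/\tau}\qquad\text{for }Y_2\ge0.
\end{equation}

Let $\eta(Y_2)$ be a cutoff that equals $1$ for $Y_2\le\frac12\eps^{-1/2}$ and $0$ for $Y_2\ge\frac34\eps^{-1/2}$. On $\{Y_2>0\}$, test the equation for $\zeta$ in \eqref{moving} with $\eta\Gamma$, and the equation for $\Gamma$ with $\eta\zeta$. For each $\tau_1\in[1,2]$ this yields
\begin{equation}\label{duhamel}
\zeta(y_0)=\int(\eta\Gamma\zeta)(\tau_1,Y)\,dY+\sigma\int_0^{\tau_1}\!\!\int\eta\,(\theta-\theta_0)\,b\cdot\nabla\Gamma\,dY\,d\tau+O(\eps).
\end{equation}
The error consists of the terms that contain $\nabla\eta$. They are supported at distance at least $\frac14\eps^{-1/2}$ from $Y_0$, where the estimates for $\Gamma$ and $\nabla\Gamma$ carry a factor $e^{-c/\eps}$. On the other hand, the $L^2$ norms of $\zeta$, $\nabla\zeta$ and $b$ over a period are bounded by a power of $1/\eps$.

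We average \eqref{duhamel} over $\tau_1\in[1,2]$. Since $\zeta=0$ at $X_2=0$, \eqref{Zenergy} gives
\[
\int_1^2\zeta(\tau,Y)^2d\tau\le C\eps Y_2\|\nabla_y\zeta\|_{L^2(\Omega)}^2\le CY_2\ln\Lambda.
\]
By \eqref{gamma}, the average of the first term in \eqref{duhamel} is thus bounded by the second term in \eqref{layer}.

To estimate the remaining integral, split it into time intervals $[\ell,2\ell]$ with $\ell=1,\frac12,\frac14,\dots$. For each $\ell$, tile the half-plane by squares $B$ of side $\sqrt\ell$, and let $m_B=\dist(B,Y_0)/\sqrt\ell$. By \eqref{gamma} and Proposition \ref{prop-par}(i), the $L^q$ mean of $\nabla\Gamma$ over $[\ell,2\ell]\times B$ is at most
\[
C\ell^{-3/2}\min\{1,h/\sqrt\ell\}^\alpha e^{-cm_B^2}.
\]
On this set, which has measure $\ell^2$, \eqref{holder} gives
\[
\eta|\theta-\theta_0|\le C(1+m_B)\min\{1,\sqrt\ell/h\}^\alpha.
\]
For fixed $Y$, integration in $\tau$ is integration in $X_1$, so \eqref{bbound} bounds the $L^{q'}$ mean of $b$ there (we set $b=0$ outside the strip). We apply H\"older's inequality and sum over $B$ and $\ell$. The second term in \eqref{duhamel} is then at most
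\[
C\sum_\ell\frac1{\sqrt{S(\ell)}}\min\Big\{\frac h{\sqrt\ell},\frac{\sqrt\ell}h\Big\}^\alpha\le\frac C{\sqrt{S(h)}}.
\]
In the last step we used $S(h)\le S(\ell)\big(1+|\ln(h/\sqrt\ell)|\big)$. As $\eps\le S(h)^{-1/2}$, this proves \eqref{layer}. $\Box$

\section{An extension to plates with friction and examples}\label{sec-ext}

\subsection{The main result for Navier-slip plates}

Replace the condition $\partial_zu_1=0$ in \eqref{BC} by
\begin{equation}\label{navier}
\partial_zu_1=\beta u_1\ \text{ at }z=0,\qquad\partial_zu_1=-\beta u_1\ \text{ at }z=1,
\end{equation}
where $1/\beta$ is the slip length. Upper bounds on $\Nus$ for this problem can be found in \cite{DNN}. Let $B_a=2\int_0^a(\partial_z\phi_0(x,0))^2dx$.

\begin{thm}\label{thm-navier}
For any $a>0$, $\sigma\in(0,\infty)$ and $\beta\in[0,\infty)$, the problem with the boundary condition \eqref{navier} has smooth steady $2a$-periodic solutions for all large $\Ra$, with
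\[
\lim_{\Ra\to\infty}\frac{\Nus}{\Ra^{1/3}}=\frac{E_a^{4/3}}{a\,(a+\beta B_a)^{1/3}}.
\]
\end{thm}

\noindent{\bf Proof.} Constants may now depend on $\beta$. Let $\lambda_\beta=(E_a/(a+\beta B_a))^{2/3}$ and $J=[\lambda_\beta/2,2\lambda_\beta]$. Condition \eqref{navier} says that the rescaled vorticity equals $g=\beta(2z-1)\phi_z$ on the plates. Note that $g$ vanishes on the vertical sides of $\Omega$, that $\|g\|_{W^{1,4}}\le C$, and that $|g|\le CrS(r)$ on $\partial\Omega$. We keep \eqref{eq-phi}--\eqref{eq-zeta}, but take as the new vorticity $\tilde\zeta=\zeta+w$, where
\[
v\cdot\nabla w=\sigma\eps^2\Delta w\ \text{ in }\Omega,\qquad w=g\ \text{ on }\partial\Omega.
\]

We claim that $w$ obeys the bounds of Lemma \ref{lem-Z}. The maximum principle gives $|w|\le C$, and then \eqref{decay} gives $|w-w(y_c)|\le\eps$ on $\{n\ge\eps\Lambda^2\}$. The $W^{1,4}$ estimate for the Dirichlet Laplacian, applied to $w-g$, gives $\|\nabla w\|_4\le C\eps^{-2}$.

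Now let $r(y_0)\le\sqrt\eps\Lambda^{-2}$, so that $h\le C\Lambda^{-3}$ and $D(X_1(y_0))\le\eps$. In the moving frame, $-w_\tau=\sigma\nabla\cdot(\cA\nabla w)$ on the half-cylinder
\[
|\tau|<\Lambda^{-2},\qquad|Y|<\Lambda^{-1},\qquad Y_2>0.
\]
On its flat side we have $r^2\le CD\le C\Lambda^{-2}$, and so $|w|\le C\Lambda^{-1/2}$. Let $W$ be the solution that vanishes on the flat side and equals $1$ on the rest of the parabolic boundary. By comparison, $|w|\le C\Lambda^{-1/2}+CW$. Proposition \ref{prop-par}(i), applied to the odd extension of $W$, then yields
\[
|w(y_0)|\le C\Lambda^{-1/2}+C(h\Lambda)^\alpha=o(\delta).
\]
This proves the claim. Thus $(\lambda',\tilde\zeta)$ satisfies \eqref{class}, with $\lambda'=\tilde\zeta(y_c)$.

Testing the equation for $w$ with $\phi$ gives $\int_\Omega\nabla w\cdot\nabla\phi\,dy=0$, so \eqref{balance} holds with $\tilde\zeta$ in place of $\zeta$. Its left side is now
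\[
\int_\Omega\tilde\zeta\omega\,dy+\beta\int_{\{z=0,1\}}\phi_z^2\,dx.
\]
It follows that $\lambda'=\Psi(\lambda)+o(1)$, where
\[
\Psi(\lambda)=\frac{E_a\lambda^{-1/2}-\beta B_a\lamb\!}{a}\Big|_{\lamb=\lambda}
\]
stands for the decreasing function $\lambda\mapsto(E_a\lambda^{-1/2}-\beta B_a\lambda)/a$. Its only fixed point is $\lambda_\beta$.

For large $\beta$ the function $\Psi$ need not map $J$ into itself, so we modify the map. Let $\mu$ be the point of $J$ nearest to $\lambda'$, and consider
\[
(\lambda,\omega)\mapsto\big(\mu,\ \tilde\zeta+(\mu-\lambda')1_{\{n\ge\eps\}}\big).
\]
Since $|\mu-\lambda'|\le C$, this map sends $\cK$ into itself. It is continuous and compact, because $\tilde\zeta\in W^{1,4}$ is bounded for fixed $\eps$ and depends continuously on $\omega$. Hence it has a fixed point.

If $\lambda'>2\lambda_\beta$ at the fixed point, then $\lambda=\mu=2\lambda_\beta$, which contradicts $\Psi(2\lambda_\beta)<\lambda_\beta$. Likewise $\lambda'<\lambda_\beta/2$ is impossible. So $\lambda'=\mu=\lambda$ and $\omega=\tilde\zeta$. Reflection in $x$ gives a steady solution, which is smooth by elliptic regularity in the strip. Finally $\lambda\to\lambda_\beta$, and Lemma \ref{lem-T} gives $\eps\,\Nus\to\sqrt{\lambda_\beta}\,E_a/a$. $\Box$

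\subsection{Examples}

We return to stress-free plates.

\begin{example}{\bf Square rolls.}
When $a=1$, the four intervals in \eqref{child} have equal length. This case was solved by Soward \cite{Sow} with the Wiener--Hopf method. In our normalization his result reads
\[
E_1=\frac1{\sqrt\pi}\sum_{k=0}^\infty\frac{(-1)^k}{\sqrt{2k+1}}\approx0.3767.
\]
Thus $\Nus/\Ra^{1/3}\to E_1^{4/3}\approx0.272$ for square rolls, at every finite Prandtl number.
\end{example}

\begin{example}{\bf Arrays of rolls.}
Fix $a$ and positive integers $k,m$. Take the solution from Theorem \ref{thm-main} with width $a'=ma/k$ and Rayleigh number $\Ra/m^4$. Extend it to the plane by reflections, and write its temperature as $1-z+\chi$. Then the pair $mu(my)$, $1-z+\chi(my)/m$ solves \eqref{RB}--\eqref{BC} with Rayleigh number $\Ra$ and period $2a$. It has $k\times m$ rolls in $\Omega$, and
\[
\frac{\Nus}{\Ra^{1/3}}\to\Big(\frac{E_{a'}}{ma'}\Big)^{4/3}.
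\]
Hence each period admits infinitely many distinct families of steady solutions that obey the one-third law.
\end{example}

\begin{thebibliography}{99}
\small
\bibitem{Aro} D.~G. Aronson, Bounds for the fundamental solution of a parabolic equation, Bull. Amer. Math. Soc. 73 (1967), 890--896.
\bibitem{Bat} G.~K. Batchelor, On steady laminar flow with closed streamlines at large Reynolds number, J. Fluid Mech. 1 (1956), 177--190.
\bibitem{Chi} S. Childress, Alpha-effect in flux ropes and sheets, Phys. Earth Planet. Inter. 20 (1979), 172--180.
\bibitem{CC} G.~P. Chini and S.~M. Cox, Large Rayleigh number thermal convection: heat flux predictions and strongly nonlinear solutions, Phys. Fluids 21 (2009), 083603.
\bibitem{DJLW} Z. Ding, X. Jin, H. Li and B. Wen, Rigorous $\Ra^{2/5}$ bound on heat transport in stress-free Rayleigh--B\'enard convection, arXiv:2612.03184.
\bibitem{DC} C.~R. Doering and P. Constantin, Variational bounds on energy dissipation in incompressible flows. III. Convection, Phys. Rev. E 53 (1996), 5957--5981.
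\bibitem{DNN} T.~D. Drivas, H.~Q. Nguyen and C. Nobili, Bounds on heat flux for Rayleigh--B\'enard convection between Navier-slip fixed-temperature boundaries, Phil. Trans. R. Soc. A 380 (2022), 20210025.
\bibitem{FP} A. Fannjiang and G. Papanicolaou, Convection enhanced diffusion for periodic flows, SIAM J. Appl. Math. 54 (1994), 333--408.
\bibitem{FGLT} M. Fei, C. Gao, Z. Lin and T. Tao, Prandtl--Batchelor flows on a disk, Comm. Math. Phys. 397 (2023), 1103--1161.
\bibitem{FPa} J. F\"oldes and J.~H. Park, A lower bound on the Nusselt number in stochastically forced Rayleigh--B\'enard convection, arXiv:2611.32984.
\bibitem{GS} M. Giaquinta and M. Struwe, On the partial regularity of weak solutions of nonlinear parabolic systems, Math. Z. 179 (1982), 437--451.
\bibitem{How} L.~N. Howard, Heat transport by turbulent convection, J. Fluid Mech. 17 (1963), 405--432.
\bibitem{KS} A. Kiselev and V. \v Sver\'ak, Small scale creation for solutions of the incompressible two-dimensional Euler equation, Ann. of Math. 180 (2014), 1205--1220.
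\bibitem{Kor} L. Koralov, Random perturbations of 2-dimensional Hamiltonian flows, Probab. Theory Related Fields 129 (2004), 37--62.
\bibitem{Mal} W.~V.~R. Malkus, The heat transport and spectrum of thermal turbulence, Proc. R. Soc. A 225 (1954), 196--212.
\bibitem{Mos} J. Moser, A Harnack inequality for parabolic differential equations, Comm. Pure Appl. Math. 17 (1964), 101--134.
\bibitem{Nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958), 931--954.
\bibitem{NPR} A. Novikov, G. Papanicolaou and L. Ryzhik, Boundary layers for cellular flows at high P\'eclet numbers, Comm. Pure Appl. Math. 58 (2005), 867--922.
\bibitem{NR} A. Novikov and L. Ryzhik, Boundary layers and KPP fronts in a cellular flow, Arch. Ration. Mech. Anal. 184 (2007), 23--48.
\bibitem{Pri} C.~H.~B. Priestley, Convection from a large horizontal surface, Aust. J. Phys. 7 (1954), 176--201.
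\bibitem{Rab} P.~H. Rabinowitz, Existence and nonuniqueness of rectangular solutions of the B\'enard problem, Arch. Ration. Mech. Anal. 29 (1968), 32--57.
\bibitem{Ray} Lord Rayleigh, On convection currents in a horizontal layer of fluid, when the higher temperature is on the under side, Phil. Mag. 32 (1916), 529--546.
\bibitem{RZ} L. Ryzhik and A. Zlato\v s, KPP pulsating front speed-up by flows, Commun. Math. Sci. 5 (2007), 575--593.
\bibitem{Sow} A.~M. Soward, Fast dynamo action in a steady flow, J. Fluid Mech. 180 (1987), 267--295.
\bibitem{Sta} G. Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, Ann. Inst. Fourier 15 (1965), 189--257.
\bibitem{TO} D.~L. Turcotte and E.~R. Oxburgh, Finite amplitude convective cells and continental drift, J. Fluid Mech. 28 (1967), 29--42.
\bibitem{WGLCD} B. Wen, D. Goluskin, M. LeDuc, G.~P. Chini and C.~R. Doering, Steady Rayleigh--B\'enard convection between stress-free boundaries, J. Fluid Mech. 905 (2020), R4.
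\bibitem{WD} J.~P. Whitehead and C.~R. Doering, Ultimate state of two-dimensional Rayleigh--B\'enard convection between free-slip fixed-temperature boundaries, Phys. Rev. Lett. 106 (2011), 244501.
\bibitem{Zla} A. Zlato\v s, Exponential growth of the vorticity gradient for the Euler equation on the torus, Adv. Math. 268 (2015), 396--403.
\end{thebibliography}

\end{document}
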